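# Critical stable SDEs with bounded measurable drift: existence and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a non-degenerate symmetric 1-stable process in $\mathbb R^d$. Chaudru de Raynal, Menozzi and Priola proved that $dX=b(X)\,dt+dZ$ is weakly well posed for bounded continuous $b$. We decide whether this extends to bounded measurable drifts of arbitrary size. A Krylov estimate always holds, and weak solutions always exist. Uniqueness in law fails: for every such $Z$ with $d\ge2$, there is a two-valued drift, locally constant outside a closed null set, with two strong solutions of different laws from every starting point. The same happens for $d=1$ with a time-dependent drift. The method also shows that uniqueness in law fails for uniformly elliptic planar diffusions with measurable time-dependent coefficients.

## 1. Introduction

Let $Z$ be a Lévy process in $\mathbb R^d$ with
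$$\mathbb E e^{\mathrm i\xi\cdot Z_t}=e^{-t\psi(\xi)},\qquad \psi(\xi)=\int_{\mathbb S^{d-1}}|\xi\cdot\theta|\,\mu(d\theta)>0\quad(\xi\neq0).$$
The finite measure $\mu$ may be singular, so both the isotropic and the cylindrical Cauchy process are included. We write $\nu$ for the Lévy measure and $L$ for the generator. After a dilation of space we may assume $\psi(e_1)=1$. We study
$$X_t=x+\int_0^t b(s,X_s)\,ds+Z_t. \tag{1.1}$$
The scaling $X_t\mapsto X_{rt}/r$ preserves both the noise and $\|b\|_\infty$. A large discontinuous drift is therefore not a small perturbation at any scale.

### Known results

For isotropic $\alpha$-stable noise with $\alpha>1$, bounded measurable drifts give a weakly well-posed equation [11, 22]. For $\alpha<1$, uniqueness can fail even for Hölder drifts [22].

For $\alpha=1$ and bounded **continuous** $b=b(x)$, well-posedness was proved by Tanaka, Tsuchiya and Watanabe for $d=1$ [22], by Komatsu for a class of absolutely continuous $\mu$ [11], and by Chaudru de Raynal, Menozzi and Priola in general [3].

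For **measurable** $b$, the results I know of assume smallness, apart from work on the autonomous one-dimensional problem (see Proposition 4). Examples are [11, 23] and Kurenok's existence theorem [13], which requires $d=1$ and $|b|\le 1/2$. Zhao [25] proved uniqueness under a smallness condition in the scale-invariant class $C^{1-\alpha}$, $\alpha<1$, and asked whether uniqueness can fail in that class. The problem considered here is the $\alpha=1$ form of that question.

For the isotropic process, Silvestre [20] proved Hölder estimates for the Kolmogorov equation with any bounded drift. Hölder estimates do not give Krylov estimates, which can fail for non-local operators with measurable kernels [10].

For uniformly elliptic diffusions with measurable coefficients, uniqueness in law holds for $d=1$, and for $d=2$ if the coefficients do not depend on time [21, §7.3]. It fails for $d\ge3$, by Nadirashvili [17] and Safonov [19]. To my knowledge the time-dependent planar case has remained open.

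### New results

**Theorem 1 (non-uniqueness).** *There is an explicit number $B\approx11.49$ with the following property. Fix $Z$, a number $\varepsilon\in(0,\frac12)$, and one of the two cases*

* *(a) $d\ge2$ and $b(x)=\beta(x_1,x_2)e_1$;*
* *(b) $d\ge1$ and $b(t,x)=\beta(x_1,t)e_1$.*

*Then there is a $\mathbb Z^2$-periodic Borel function $\beta:\mathbb R^2\to\{-3,B\}$, locally constant outside a closed null set, such that for every $x\in\mathbb R^d$ equation (1.1) has two strong solutions $X^{(0)},X^{(1)}$ with*
$$\mathbb E\sup_{t\le1}\big|X^{(j)}_t-(x+jte_1+Z_t)\big|\le\varepsilon,\qquad j=0,1. \tag{1.2}$$
*These solutions have different laws.*

Thus continuity in [3] cannot be replaced by continuity almost everywhere, for any admissible noise in dimension $d\ge2$.

**Theorem 2 (Krylov estimate and existence).** *For every $K<\infty$ there are $p,C<\infty$, depending only on $K$ and the law of $Z$, with the following property. Suppose $Z$ is a Lévy process for a filtration $(\mathcal F_t)$, $X_0$ is $\mathcal F_0$-measurable, $(b_t)$ is progressively measurable with $|b_t|\le K$, and $X_t=X_0+\int_0^tb_s\,ds+Z_t$. Then*
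$$\mathbb E\int_0^\infty e^{-t}|f(t,X_t)|\,dt\le C\|f\|_{L^p(\mathbb R^{1+d})} \tag{1.3}$$
*for all Borel $f$. Moreover, (1.1) has a weak solution for every bounded Borel $b$ and every initial law.*

By (1.3), changing $b$ on a null set does not change the set of solutions. So Theorem 1 is not caused by a bad choice of representative of $b$.

**Theorem 3 (planar diffusions).** *There are $\mathbb Z^3$-periodic Borel functions $a_1,a_2:\mathbb R\times\mathbb R^2\to(0,\infty)$, taking finitely many values and locally constant outside a closed null set, such that*
$$dX^l_t=\sqrt{a_l(t,X_t)}\,dW^l_t,\qquad l=1,2,$$
*has two weak solutions with different laws from every initial time and position. Here $W$ is a planar Brownian motion.*

The dimensions in Theorem 1 are optimal.

**Proposition 4.** *If $d=1$ and $b=b(x)$ is bounded and Borel, then (1.1) is weakly well posed.*

I do not claim Proposition 4 as new. It is closely related to the work of Motoo [15] and Tsuchiya [24] on obliquely reflected planar Brownian motion; see also [2]. A short proof is included.

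### Method

If a drift $\beta e_1$ oscillates rapidly in $x_2$ or in $t$, the effective drift is the mean of $\beta$. If it oscillates rapidly in $x_1$, the effective drift is the tangent of the mean of $\arctan\beta$. Starting from the constant drifts $0$ and $1$, we alternate these two kinds of oscillation. The solutions barely change, while the two drifts come to agree almost everywhere.

Repeated homogenization as a source of non-uniqueness goes back to [17, 19]. The iteration used here is modelled on laminates in convex integration [1, 16], recently applied to parabolic Sobolev estimates in [5]. The averaging of angles is familiar from oblique reflection [2, 15].

For Theorem 2 we smooth the occupation measure over successive dyadic scales. The local averages of the drift form a bounded martingale, so their variances are summable. These variances control the growth of entropy, however large $K$ is. This is in the spirit of rigidity theorems for PDE-constrained measures [4, 9], which we do not use.

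Sections 2–4 prove Theorems 1 and 3. Section 5 proves Theorem 2 and is independent of them. Section 6 proves Proposition 4. Throughout, $\mathbb T=\mathbb R/\mathbb Z$ and filtrations satisfy the usual conditions.

## 2. A lamination lemma

Let $U$ be an open subset of a Euclidean space, and let $\mathcal A$ be the set of Lipschitz maps $\mathbb T^m\to U$. For each coordinate direction $i$ of $\mathbb T^m$, let $\Theta_i$ be a smooth diffeomorphism of $U$ onto a convex open set. Given $i$ and a Lipschitz map $a:\mathbb T^m\times\mathbb T\to U$, define elements of $\mathcal A$ by
$$a^k(z)=a(z,kz_i)\quad(k\in\mathbb N),\qquad \bar a(z)=\Theta_i^{-1}\Big(\int_{\mathbb T}\Theta_i(a(z,y))\,dy\Big).$$
Let $\mathsf d$ be a pseudometric on $\mathcal A$. The homogenization hypothesis is:

**(H)** For every such $i$ and $a$, $\mathsf d(a^k,\bar a)\to0$ as $k\to\infty$.

A *state* is a pair $v=(v^{(0)},v^{(1)})\in U^2$. It is *diagonal* if $v^{(0)}=v^{(1)}$. We apply $\Theta_i$ to states componentwise. A state $v$ *splits* into $v^+$ and $v^-$, in direction $i$ and with weight $\lambda\in(0,1)$, if
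$$\Theta_i(v)=\lambda\Theta_i(v^+)+(1-\lambda)\Theta_i(v^-).$$

A *splitting system* is a finite list $V$ of states, with repetitions allowed, such that:

* each non-diagonal $v\in V$ is assigned a splitting into members $v^\pm$ of $V$, with direction $i_v$ and weight $\lambda_v$;
* from each $v\in V$, some chain of steps $v\to v^\pm$ leads to a diagonal state.

**Lemma 5.** *Assume (H). Let $V$ be a splitting system, $v_*\in V$ and $\varepsilon>0$. Then there exist increasing open sets $D_n\subset\mathbb T^m$ whose union $D$ has full measure, a Borel map $a:\mathbb T^m\to\{u:(u,u)\in V\}$ that is locally constant on $D$, and maps $a_n^{(j)}\in\mathcal A$ with values in a fixed compact subset of $U$, such that for $j=0,1$ and $n\ge0$,*
$$a_0^{(j)}\equiv v_*^{(j)},\qquad \mathsf d\big(a_n^{(j)},a_{n+1}^{(j)}\big)\le2^{-n-1}\varepsilon,\qquad a_n^{(j)}=a\ \text{ on }D_n .$$

*Proof.* Consider the Markov chain on $V$ that moves from $v$ to $v^+$ with probability $\lambda_v$, moves to $v^-$ otherwise, and stops at diagonal states. Its expected stopping time $T(v)$ is finite. It vanishes at diagonal states, and at the other states
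$$T(v)=1+\lambda_vT(v^+)+(1-\lambda_v)T(v^-). \tag{2.1}$$
For non-diagonal $v$ and $s\in[0,1]$, put
$$\gamma_v(s)=\Theta_{i_v}^{-1}\big(s\,\Theta_{i_v}(v^+)+(1-s)\Theta_{i_v}(v^-)\big).$$

An *arrangement* is a Lipschitz map $\mathbf a:\mathbb T^m\to U^2$ together with finitely many disjoint open *cells* covering almost all of $\mathbb T^m$. Each cell $O$ is of one of two types.

* *Frozen*: on $O$, $\mathbf a$ is a constant diagonal state from $V$. The cost of $O$ is $0$.
* *Active*: $O$ is labelled by a non-diagonal $v\in V$, and $\mathbf a=\gamma_v(s)$ on $O$ for a locally Lipschitz $s:O\to[0,1]$. The cost of $O$ is $\int_O\big(1+sT(v^+)+(1-s)T(v^-)\big)\,dz$.

A cell $O$ on which $\mathbf a$ equals a constant $v\in V$ can be declared frozen if $v$ is diagonal, and active with $s\equiv\lambda_v$ otherwise. By (2.1), its cost is $T(v)|O|$ in both cases. We start from $\mathbf a_0\equiv v_*$ with a single cell.

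We now refine one active cell $O$, with label $v$, function $s$ and direction $i=i_v$. Let $\delta\in(0,1)$. Choose a finite union $O'\Subset O$ of open boxes with $|O\setminus O'|<\delta$, and a function $\eta\in C_c^\infty(O;[0,1])$ equal to $1$ on $O'$. The function
$$\sigma(s,y)=\delta^{-1}\big|[y,y+\delta]\cap([0,s]+\mathbb Z)\big|$$
is Lipschitz on $[0,1]\times\mathbb T$, takes values in $[0,1]$, and has mean $s$ in $y$. Put
$$\mathbf A(z,y)=\gamma_v\big((1-\eta(z))s(z)+\eta(z)\sigma(s(z),y)\big)\quad(z\in O),$$
and $\mathbf A(z,y)=\mathbf a(z)$ for $z\notin O$.

The map $\mathbf A$ is Lipschitz. Since $\Theta_i\circ\gamma_v$ is affine, $\bar{\mathbf A}=\mathbf a$. We replace $\mathbf a$ by $\mathbf A^k$. This changes nothing outside $O$. By (H), both components move by an arbitrarily small $\mathsf d$-distance if $k$ is large.

Write $\{y\}$ for the fractional part of $y$. The new map equals $v^+$ and $v^-$, respectively, on the open sets
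$$\{z\in O':0<\{kz_i\}<s(z)-\delta\},\qquad\{z\in O':s(z)<\{kz_i\}<1-\delta\}.$$
As $k\to\infty$, their measures tend to $\int_{O'}(s-\delta)_+$ and $\int_{O'}(1-s-\delta)_+$. For large $k$ they therefore contain finite unions of open boxes $O^+$ and $O^-$ whose measures are within $3\delta$ of $\int_Os$ and $\int_O(1-s)$.

Declare $O^\pm$ to be cells with the constant values $v^\pm$. Keep $O\setminus\overline{O^+\cup O^-}$, which has measure at most $6\delta$, as an active cell with label $v$. The total cost has decreased by at least $|O|-C\delta$, where $C$ depends only on $V$.

To obtain $\mathbf a_{n+1}$ from $\mathbf a_n=(a_n^{(0)},a_n^{(1)})$, refine each active cell of $\mathbf a_n$ once. Let $\alpha_n$ be the total measure of these cells. Taking each $\delta$ small and then each $k$ large, we obtain the stated bounds on $\mathsf d$ and
$$\operatorname{cost}(\mathbf a_{n+1})\le\operatorname{cost}(\mathbf a_n)-\alpha_n+2^{-n}.$$
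Costs are non-negative, so $\sum\alpha_n<\infty$.

Let $D_n$ be the union of the frozen cells of $\mathbf a_n$. Frozen cells are never modified, and $|D_n|=1-\alpha_n\to1$. Define $a$ by the frozen values on $D$, and by any one diagonal value off $D$. Finally, every $\mathbf a_n$ takes values in the compact set $V\cup\bigcup_v\gamma_v([0,1])$. ∎

## 3. Proof of Theorem 1

Let $S_t=(Z^1_t,Z^2_t)$ in case (a), and $S_t=(Z^1_t,t)$ in case (b). In both cases $\mathbb Ee^{\mathrm i\xi\cdot S_t}=e^{-t\Psi(\xi)}$, where $\Psi$ is continuous and positively homogeneous of degree one, with $\Psi(\pm e_1)=1$ and $\Psi(\pm e_2)\ne0$.

Take $m=2$ and $U=\mathbb R$. For $\beta\in\mathcal A$ and $z\in\mathbb R^2$, let $Y^\beta$ be the unique solution of
$$Y_t=z+e_1\int_0^t\beta(Y_s)\,ds+S_t.$$
Set
$$\Theta_1=\arctan,\qquad\Theta_2=\mathrm{id},\qquad\mathsf d(\beta,\beta')=\sup_z\mathbb E\sup_{t\ge0}e^{1-t}|Y_t^\beta-Y_t^{\beta'}|.$$

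**Lemma 6.** *Hypothesis (H) holds.*

*Proof.* Fix $i$ and a Lipschitz function $\beta(z,y)$. Let $A$ be the operator in the variable $y$ that multiplies $e^{2\pi\mathrm ily}$ by $-\Psi(2\pi le_i)$. We first show that for each $\delta>0$ there is a real trigonometric polynomial $\chi(z,y)$ with
$$\big|A\chi+\mathbf 1_{\{i=1\}}\beta\,\partial_y\chi+\beta-\bar\beta\big|\le\delta. \tag{3.1}$$

If $i=2$, then $\bar\beta-\beta$ has mean zero in $y$. Approximate it uniformly by a Fejér mean and apply $A^{-1}$.

If $i=1$, then $A=-H\partial_y$, where $H$ is the conjugate function operator on $\mathbb T$, with symbol $-\mathrm i\operatorname{sgn}l$. Put
$$\theta=\arctan\beta,\qquad\bar\theta=\int_{\mathbb T}\theta\,dy,\qquad\Phi=e^{-H\theta+\mathrm i\theta},\qquad w=\operatorname{Re}\Phi .$$
Since $\theta$ is Lipschitz, $H\theta$ is jointly continuous. For fixed $z$, $\Phi$ is the boundary value of a holomorphic function on the unit disc that equals $e^{\mathrm i\bar\theta}$ at the origin. Also $\operatorname{Im}\Phi=\beta w$. Hence
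$$\int_{\mathbb T}w\,dy=\cos\bar\theta,\qquad\beta w-Hw=\sin\bar\theta. \tag{3.2}$$
So $u=w/\cos\bar\theta$ has mean one in $y$, both $u$ and $Hu$ are continuous, and $\beta u-Hu=\tan\bar\theta=\bar\beta$. Choose $\chi$ so that $\partial_y\chi$ is a Fejér mean of $u-1$ of high order. This gives (3.1).

Now let $\chi_k(z)=k^{-1}\chi(z,kz_i)$, and let $\mathcal G$ be the generator of $S$. For $n\in\mathbb Z^2$ and $l\in\mathbb Z$, we have $k^{-1}\Psi(2\pi(n+kle_i))\to\Psi(2\pi le_i)$. Therefore $\mathcal G\chi_k(z)-(A\chi)(z,kz_i)\to0$ uniformly. By (3.1), for large $k$,
$$\big|(\mathcal G+\beta^k\partial_1)\chi_k+\beta^k-\bar\beta\big|\le2\delta.$$

Apply Itô's formula to $\chi_k(Y^{\beta^k})$. Since $|\chi_k|\le C_\chi/k$ and $|\nabla\chi_k|\le C_\chi$, the martingale part $M$ satisfies
$$\mathbb E\sup_{t\le T}M_t^2\le C_\chi T\int\min(|h|^2,k^{-2})\,\nu(dh)\longrightarrow0.$$
As $\delta$ was arbitrary, the process $R^k_t=\int_0^t(\beta^k-\bar\beta)(Y_s^{\beta^k})\,ds$ satisfies $\sup_z\mathbb E\sup_{t\le T}|R_t^k|\to0$ for each $T$. Gronwall's lemma gives
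$$\sup_{t\le T}|Y_t^{\beta^k}-Y_t^{\bar\beta}|\le e^{T\operatorname{Lip}\bar\beta}\sup_{t\le T}|R_t^k|.$$
For $t>T$ use the bound $|Y_t^{\beta^k}-Y_t^{\bar\beta}|\le2t\|\beta\|_\infty$. ∎

**The splitting system.** Put
$$\lambda=\frac4\pi\arctan\frac18,\qquad\vartheta=\frac{\arctan3}{1-\lambda},\qquad B=\tan\vartheta .$$
Since $\lambda<1/6$ and $\arctan3<5/4$, we have $\vartheta<3/2<\pi/2$. Using $\arctan5-\arctan3=\arctan\frac18$, we obtain
$$(0,1)=\tfrac12(3,5)+\tfrac12(-3,-3),$$
$$(\arctan3,\arctan5)=\lambda\,(\arctan0,\arctan1)+(1-\lambda)(\vartheta,\vartheta).$$
Thus $(0,1)$ splits in direction $2$ into $(3,5)$ and $(-3,-3)$, and $(3,5)$ splits in direction $1$ into $(0,1)$ and $(B,B)$. These four states form a splitting system.

**Passage to the limit.** Apply Lemma 5 with $v_*=(0,1)$. It gives uniformly bounded functions $\beta_n^{(j)}$, sets $D_n\uparrow D$, and $\beta:\mathbb T^2\to\{-3,B\}$. We lift them periodically to $\mathbb R^2$.

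Fix $x$ and $j$. Let $z=(x_1,x_2)$ in case (a), and $z=(x_1,0)$ in case (b). Write $Y^n=Y^{\beta_n^{(j)}}$. The $\mathsf d$-increments are summable, so $Y^n$ converges almost surely, locally uniformly, to a process
$$Y_t=z+e_1I_t+S_t.$$
Here $I$ is adapted to the completed filtration of $Z$, is Lipschitz with a deterministic constant, and satisfies $\mathbb E\sup_{t\le1}|I_t-jt|\le\varepsilon$.

Put $X^{(j)}_t=x+e_1I_t+Z_t$. Theorem 2 applies to this process. Hence, almost surely, $Y_t\in D$ for almost every $t$. For such $t$, the point $Y_t$ has a neighbourhood on which $\beta_n^{(j)}\equiv\beta(Y_t)$ for all large $n$. So $\beta_n^{(j)}(Y^n_t)\to\beta(Y_t)$, and dominated convergence gives $I_t=\int_0^t\beta(Y_s)\,ds$.

Therefore $X^{(j)}$ is a strong solution of (1.1) satisfying (1.2). The path functional $\int_0^1e_1\cdot b(s,X^{(j)}_s)\,ds$ has expectation within $\varepsilon<\frac12$ of $j$. The two laws are therefore different. ∎

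## 4. Proof of Theorem 3

Take $m=3$, with coordinates $z=(z_0,z_1,z_2)=(t,x_1,x_2)$, and $U=(0,\infty)^2$. Identify $(a_1,a_2)\in U$ with the triple $(a_0,a_1,a_2)$, where $a_0=1$. Put
$$\Theta_i(a)=(a_l/a_i)_{l\ne i},\qquad i=0,1,2.$$
For $a\in\mathcal A$, let $P_z^a$ be the law on $C([0,\infty);\mathbb R^2)$ of the unique solution of
$$dM^l_t=\sqrt{a_l(Y_t)}\,dW_t^l,\qquad M_0=0,\qquad Y_t=z+(t,M_t).$$
Let $\mathsf d(a,a')$ be the supremum over $z$ of the Prokhorov distance between $P_z^a$ and $P_z^{a'}$.

**Hypothesis (H) holds.** Fix $i$, a Lipschitz map $a(z,y)$, and $l\in\{1,2\}$. By the definition of $\bar a$,
$$\int_{\mathbb T}\frac{a_l}{a_i}\,dy=\frac{\bar a_l}{\bar a_i},\qquad\int_{\mathbb T}\frac1{a_i}\,dy=\frac1{\bar a_i}.$$
So $g=(a_l-\bar a_l)/a_i$ has mean zero in $y$. Given $\delta>0$, choose a trigonometric polynomial $\chi$ as follows.

* If $i=0$, require $|\partial_y\chi-g|\le\delta$ and put $\chi_k=k^{-1}\chi(z,kz_0)$.
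* If $i\ne0$, require $|\frac12\partial_y^2\chi-g|\le\delta$ and put $\chi_k=k^{-2}\chi(z,kz_i)$.

In both cases $\chi_k$ and $\nabla_x\chi_k$ are $O(1/k)$, and
$$\big|\big(\partial_t+\tfrac12a_1^k\partial_1^2+\tfrac12a_2^k\partial_2^2\big)\chi_k-(a_l^k-\bar a_l)\big|\le\delta\|a_i\|_\infty+O(1/k).$$
Itô's formula now shows that $\int_0^t(a^k_l-\bar a_l)(Y_s)\,ds\to0$ in $L^1(P_z^{a^k})$, uniformly in $z$.

Let $z^k\to z$. The laws $P_{z^k}^{a^k}$ are tight and have uniformly bounded moments. Under any limit law, the processes $M^l$, $M^1M^2$ and $(M_t^l)^2-\int_0^t\bar a_l(Y_s)\,ds$ are therefore martingales. Since $\bar a$ is Lipschitz, the limit is $P_z^{\bar a}$. Likewise $P_{z^k}^{\bar a}\to P_z^{\bar a}$. Compactness of $\mathbb T^3$ gives (H).

**The splitting system.** The maps $\Theta_i$ depend only on ratios, so we may regard points of $U$ as positive triples up to a common factor. Write a state as $(a;r)$, meaning the pair of triples $(a,ra)$. Products of triples are taken componentwise, and $\mathbf 1=(1,1,1)$. Each of $a$ and $r$ matters only up to a positive factor. The state is diagonal exactly when $r$ is a multiple of $\mathbf 1$.

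Direct substitution gives the following rule:

> If $\theta\in(0,1)^3$, $r=\theta r^++(\mathbf 1-\theta)r^-$ and $r_i^+=r_i^-$, then $(a;r)$ splits in direction $i$, with weight $\theta_i$, into $(\theta a;r^+)$ and $((\mathbf 1-\theta)a;r^-)$.

Splittings are preserved by two kinds of symmetry: permuting the indices $0,1,2$, and exchanging the two members of every pair. Let $R=(\mathbf 1;(1,1,5))$, and call its finitely many images under these symmetries *reference states*. Call a state *mild* if it is an image of $(a;(1,1,4))$ for some $a$.

*Every reference state yields three mild states in two splittings.* Split $R$ in direction $0$, using
$$r^+=(1,3,9),\qquad r^-=(1,\tfrac14,1),\qquad\theta=(\tfrac12,\tfrac3{11},\tfrac12).$$
The second child is mild. Rescale the ratio of the first child to $(\frac13,1,3)$, and split it in direction $1$, using
$$r^+=(\tfrac14,1,1),\qquad r^-=(1,1,4),\qquad\theta=(\tfrac89,\tfrac12,\tfrac13).$$
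Both children are mild.

*Every mild state yields two diagonal states and a reference state in two splittings.* By symmetry, it suffices to treat $(a;(\frac14,\frac14,1))$. Split it in direction $2$, using
$$r^+=(\tfrac29,\tfrac29,1),\qquad r^-=\mathbf 1,\qquad\theta=(\tfrac{27}{28},\tfrac{27}{28},\tau).$$
The non-diagonal child is $(a';(1,1,\frac92))$ with $a'=\theta a$. Choose $\tau\in(0,1)$ so small that $a_2'\le\min(a_0',a_1')$. Split this child in direction $0$, using
$$r^+=(1,1,5),\qquad r^-=\mathbf 1,\qquad\theta_l=\frac{7a_2'}{8a_l'}.$$
Now $\theta a'$ is a multiple of $\mathbf 1$, so the non-diagonal child is $R$.

Starting from all the reference states, these operations produce a finite splitting system containing $R$.

**Passage to the limit.** Apply Lemma 5 with $v_*=R$. The two initial coefficients give Brownian motions with covariance matrices $\operatorname{diag}(1,1)$ and $\operatorname{diag}(1,5)$. Take $\varepsilon$ less than half the Prokhorov distance between their laws. Then, for every $z$, the laws $P_z^{a_n^{(j)}}$, $j=0,1$, converge to two different limits.

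Fix $j$ and $z$. By Skorokhod's theorem, realize this convergence as almost sure locally uniform convergence $M^n\to M$. We use Krylov's classical estimate [12, Ch. 2]: a planar continuous martingale $N$ with $\kappa I\le d\langle N\rangle/dt\le\kappa^{-1}I$ satisfies
$$\mathbb E\int_0^T|f(t,N_t)|\,dt\le C_{\kappa,T}\|f\|_{L^3(\mathbb R^3)}.$$
For $f\in C_c$, this bound passes from $M^n$ to $M$. Hence $z+(t,M_t)\in D$ for almost every $(t,\omega)$. At those points,
$$a_n^{(j)}(z+(t,M_t^n))\to a(z+(t,M_t)).$$
By dominated convergence, $M$ solves the martingale problem for $a$. Both limit laws therefore give weak solutions. ∎

## 5. Proof of Theorem 2

Let $N=d+1$ and $z=(t,x)\in\mathbb R^N$, and write $\nabla$ for the gradient in $z$. Constants depend only on $K$ and the law of $Z$. Call a process *admissible* if it has the form
$$Y_t=Y_0+\Big(t,\ \int_0^tb_s\,ds+Z_t\Big),$$
with $b$ and $Z$ as in Theorem 2 and $Y_0$ an $\mathcal F_0$-measurable point of $\mathbb R^N$. Define measures $\rho$ and $F$ by
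$$\rho(f)=\mathbb E\int_0^\infty e^{-t}f(Y_t)\,dt,\qquad F(f)=\mathbb E\int_0^\infty e^{-t}f(Y_t)\,b_t\,dt.$$
Then $\rho$ is a probability measure and $|F|\le K\rho$.

**Lemma 7.** *If $Y$ is admissible and $|Y_0|\le1$, then for every open $E\subset\mathbb R^N$ and every $M>1$,*
$$\rho(E)\le M|E|+C/\log M.$$

*Proof.* **Step 1: an adapted smoothing kernel.** Let $p_t$ be the density of $Z_t$. As in [3], separate the jumps of size at most one from the others. This gives $p_1=\varphi*\Pi$, where $\Pi$ is a compound Poisson law with a finite moment of order $\frac12$, and
$$\hat\varphi(\xi)=\exp\Big(-\int_{|h|\le1}(1-\cos\xi\cdot h)\,\nu(dh)\Big).$$
The integral is at least $\psi(\xi)-C$ and has polynomially bounded derivatives. So $\varphi$ is a Schwartz function.

Split $L$ in the same way. Then $Lp_1$ is a finite sum of convolutions of Schwartz functions with finite measures having moments of order $\frac12$. Consequently
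$$P(x)=\sup_{|c|\le K}\sum_{|\alpha|\le2}\big(|\partial^\alpha p_1|+|\partial^\alpha Lp_1|\big)(x-c)$$
satisfies $\int P(x)(1+|x|)^{1/2}dx<\infty$. Put $P_t(x)=t^{-d}P(x/t)$.

For $|c|\le K$ and $0<r\le1$, let
$$G_{c,r}(t,x)=\mathbf 1_{\{t>0\}}e^{-rt}p_t(x-ct).$$
Scaling and the equation $\partial_tp_t=Lp_t$ give, for $t>0$,
$$G_{c,r}\le P_t,\qquad|\nabla G_{c,r}|\le Ct^{-1}e^{-rt/2}P_t,\qquad|\nabla\nabla_xG_{c,r}|\le Ct^{-2}P_t.$$

Let $\phi$ be the probability density on $\mathbb R^N$ proportional to $(1+|z|^2)^{-(N+1)/2}$. It satisfies $|\nabla\phi|+|\nabla^2\phi|\le C\phi$. Using a smooth cutoff in $t$, split $G_{c,r}$ into parts supported in $\{t\le2\}$ and $\{t\ge1\}$. For the first part, put derivatives on $\phi$. For the second, use the bounds above. We obtain
$$|\nabla\nabla_x(\phi*G_{c,r})|\le C\phi*k,\qquad|\nabla(\phi*G_{c,r})|\le C\phi*k_r,$$
where
$$k=\mathbf 1_{\{t>0\}}(1+t)^{-2}P_t,\qquad k_r=\mathbf 1_{\{t>0\}}(1+t)^{-1}e^{-rt/2}P_t.$$
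Here $\int k(z)(1+|z|)^{1/2}dz<\infty$ and $\|k_r\|_1\le C\log(2/r)$.

In the manner of Rubio de Francia's iteration [18], set
$$\kappa=k/\|k\|_1,\qquad q=\sum_{n\ge0}2^{-n-1}\,\phi*\kappa^{*n}.$$
Then $q$ is a bounded probability density with a finite moment of order $\frac12$, and
$$\kappa*q\le2q,\qquad|\nabla q|\le Cq,\qquad q(z+h)\le C(1+|h|)^{N+1}q(z). \tag{5.1}$$
In particular $|\nabla\nabla_x(q*G_{c,r})|\le Cq$ and $|\nabla(q*G_{c,r})|\le Cq*k_r$.

Put $q_j=2^{jN}q(2^j\,\cdot)$ and $G_c=G_{c,1}$. We have $G_c(z)=r^{1-N}G_{c,r}(z/r)$. Taking $r=2^{-j}$ gives, for $j\ge0$,
$$2^{-j}|\nabla\nabla_x(q_j*G_c)|\le Cq_j,\qquad2^{-j}|\nabla(q_j*G_c)|\le s_j, \tag{5.2}$$
where the function $s_j$ does not depend on $c$ and $\|s_j\|_1\le C(1+j)2^{-j}$.

**Step 2: a sum over scales.** Let $\mu_0$ be the law of $Y_0$. For $f\in C_c^\infty$, the function $u(z)=\int G_c(h)f(z+h)\,dh$ solves $(\partial_t+L+c\cdot\nabla_x-1)u=-f$. Itô's formula for $e^{-t}u(Y_t)$ gives the distributional identity
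$$\rho=G_c*\mu_0-\operatorname{div}_x\big(G_c*(F-c\rho)\big),\qquad|c|\le K. \tag{5.3}$$

Fix $J\ge1$; no constant below depends on $J$. Set $(\rho_{J+1},F_{J+1})=(\rho,F)$ and
$$\rho_j=q_j*\rho_{j+1},\qquad F_j=q_j*F_{j+1},\qquad j=J,\dots,0.$$
Write $F_j=g_j\rho_j$, so that $|g_j|\le K$. Define the local variances
$$V_j(z)=\int q_j(z-y)\,|g_{j+1}(y)-g_j(z)|^2\rho_{j+1}(dy).$$
Expanding the square gives $V_j=q_j*(|g_{j+1}|^2\rho_{j+1})-|g_j|^2\rho_j$. The integrals therefore telescope:
$$\sum_{j=0}^J\int V_j\le K^2. \tag{5.4}$$

Convolve (5.3) with $q_j*\dots*q_J$ and differentiate. By (5.2), for every $z$ and every $|c|\le K$,
$$2^{-j}|\nabla\rho_j(z)|\le S_j(z)+C\int q_j(z-y)\,|g_{j+1}(y)-c|\,\rho_{j+1}(dy),$$
where $S_j\geq 0$ does not depend on $c$ and $\|S_j\|_1=\|s_j\|_1$. Now choose $c=g_j(z)$. The Cauchy–Schwarz inequality gives
$$2^{-j}|\nabla\rho_j|\le S_j+C\sqrt{\rho_jV_j}.$$
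By (5.1) we also have $2^{-j}|\nabla\rho_j|\le C\rho_j$. Distinguishing which of the two terms on the right is larger, we find $4^{-j}|\nabla\rho_j|^2/\rho_j\le C(S_j+V_j)$. With $u_j=\sqrt{\rho_j}$, (5.4) yields
$$\sum_{j=0}^J4^{-j}\|\nabla u_j\|_2^2\le C. \tag{5.5}$$

**Step 3: long translations.** For $1\le j\le J$ and $h\in\mathbb R^N$, put
$$\Delta_j=\|u_j-u_{j-1}\|_2,\qquad\omega_j(h)=\|u_j(\cdot-2^{1-j}h)-u_j\|_2.$$
Write $\|\Delta\|$ and $\|\omega(h)\|$ for the $\ell^2$ norms of these finite sequences. We have
$$\rho_{j-1}=\int q(h)\,\rho_j(\cdot-2^{1-j}h)\,dh. \tag{5.6}$$
The function $s\mapsto(\sqrt s-\sqrt{s'})^2$ is convex, so
$$\|\Delta\|^2\le\int q(h)\|\omega(h)\|^2dh. \tag{5.7}$$

Let $n\ge0$ be an integer. For $j\ge n$, comparing $u_j$ with $u_{j-n}$ gives
$$\omega_j(h)\le2\sum_{l=j-n+1}^j\Delta_l+2^{1-j}|h|\,\|\nabla u_{j-n}\|_2.$$
For $j<n$ use $\omega_j\le\sqrt2$. By (5.5),
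$$\|\omega(h)\|\le2n\|\Delta\|+C2^{-n}|h|+\sqrt{2n}. \tag{5.8}$$

Let $R\ge2$. Insert (5.8) into (5.7), with $n=0$ for $|h|\le R$ and $n=\lceil\log_2|h|\rceil$ otherwise. This gives
$$\|\Delta\|^2\le CR^2+C(1+\|\Delta\|^2)\int_{|h|>R}q(h)\log^2|h|\,dh.$$
For a large fixed $R$, the term containing $\|\Delta\|^2$ on the right can be absorbed. Using (5.8) once more, we conclude that
$$\|\Delta\|\le C,\qquad\|\omega(h)\|\le C\log(2+|h|). \tag{5.9}$$

**Step 4: entropy.** Each $\rho_j$ with $j\le J$ is bounded, and $\int|z|^{1/2}\rho_j\le C$. The inequality $s\log^-s\le s|z|^{1/2}+e^{-|z|^{1/2}}$ gives $\int\rho_j\log^-\rho_j\le C$. So $\mathcal E_j=\int\rho_j\log\rho_j$ is finite.

Put $f_h=\rho_j(\cdot-2^{1-j}h)$. By (5.6),
$$\mathcal E_j-\mathcal E_{j-1}=\int q(h)\int f_h\log\frac{f_h}{\rho_{j-1}}\,dz\,dh.$$
By (5.1) and (5.6), $\rho_j\le C\rho_{j-1}$, and hence $f_h\le C(1+|h|)^{N+1}\rho_{j-1}$. Apply the elementary inequality
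$$s\log s-s+1\le C\log(2+s)\,(\sqrt s-1)^2\qquad(s\ge0)$$
with $s=f_h/\rho_{j-1}$, and integrate against $\rho_{j-1}$. We get
$$\mathcal E_j-\mathcal E_{j-1}\le C\int q(h)\log(2+|h|)\,(\omega_j(h)+\Delta_j)^2dh.$$

Sum over $j$, and use (5.9) and $\rho_0\le\|q\|_\infty$. This gives $\mathcal E_J\le C$, so $\int\rho_J\log^+\rho_J\le C$. Therefore $\rho_J(E)\le M|E|+C/\log M$. Finally, $\rho_J=q_J*\rho$ converges weakly to $\rho$ as $J\to\infty$, and $E$ is open. ∎

### From Lemma 7 to the estimate (1.3)

We use a covering argument of Krylov–Safonov and Fabes–Stroock type (cf. [7]).

Suppose first that $|Y_0|\le\frac12$, and let $\sigma$ be the exit time of $Y$ from the unit ball $B_1\subset\mathbb R^N$. Then $\sigma\le2$. Also $\mathbb E\sigma\ge c_0>0$, because $|Y_t-Y_0|\le(1+K)t+|Z_t|$. By Lemma 7 there is $\delta\in(0,1)$ such that, for open $E$,
$$|E\cap B_1|\le\delta|B_1|\quad\Longrightarrow\quad\mathbb E\int_0^\sigma\mathbf 1_E(Y_t)\,dt\le\tfrac12\mathbb E\sigma. \tag{5.10}$$

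Now let $Y$ be any admissible process, and put $\mathcal O(E)=\mathbb E\int_0^\infty\mathbf 1_E(Y_t)\,dt$. Let $E$ be open and of finite measure. For each $z\in E$, by continuity, there is a radius $r(z)>0$ with
$$|E\cap B(z,r(z))|=\delta\,|B(z,r(z))|.$$
Let $E^*$ be the union of these open balls. Then $r(z)\le C|E|^{1/N}$, and Vitali's lemma gives $|E^*|\le\Lambda|E|$ with $\Lambda=3^N/\delta$. We claim that
$$\mathcal O(E)\le\tfrac12\mathcal O(E^*). \tag{5.11}$$

Let $\Gamma\subset E$ be compact. Cover it by finitely many balls $B(z_i,r_i/2)$, where $r_i=r(z_i)$. Starting from $\sigma_0=0$, define successively:

* $\tau_n$, the first time $t\ge\sigma_{n-1}$ with $Y_t\in\Gamma$;
* $i_n$, the first index $i$ with $Y_{\tau_n}\in B(z_i,r_i/2)$;
* $\sigma_n$, the first exit time from $B(z_{i_n},r_{i_n})$ after $\tau_n$.

Each excursion $[\tau_n,\sigma_n]$ moves $Y$ by at least $\min_ir_i/2$, so only finitely many occur in bounded time. Conditionally on $\{\tau_n<\infty,\ i_n=i\}$, the process $r_i^{-1}(Y_{\tau_n+r_it}-z_i)$ is admissible and starts in $B_{1/2}$. Applying (5.10) to it and summing gives
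$$\mathcal O(\Gamma)\le\tfrac12\sum_n\mathbb E[\sigma_n-\tau_n;\ \tau_n<\infty]\le\tfrac12\mathcal O(E^*).$$
Letting $\Gamma$ increase to $E$ proves (5.11).

Suppose $E$ lies in a time slab of width $2$ and $|E|\le\Lambda^{-n}$. Apply (5.11) $n$ times. The radii used at step $l$ are at most $C\Lambda^{(l-n)/N}$, so the last set lies in a slab of bounded width. The process spends a bounded time in such a slab. Hence $\mathcal O(E)\le C2^{-n}$.

It follows that $\mathcal O(E)\le C|E|^\gamma$ for all open subsets of a slab of width $2$, where $\gamma=\log2/\log\Lambda$. Take $Y_t=(t,X_t)$ and sum over slabs with the weight $e^{-t}$. We get $\rho(E)\le C|E|^\gamma$ for all open sets, and by outer regularity for all Borel sets. For $p>1/\gamma$,
$$\rho(|f|)\le\int_0^\infty\min\big(1,\,C(\|f\|_p/s)^{p\gamma}\big)\,ds\le C\|f\|_p .$$
This is (1.3).

### Existence

Let $|b|\le K$. Choose Lipschitz mollifications $b^n$ with $|b^n|\le K$ and $b^n\to b$ in $L^p_{\rm loc}$. Let $X^n=X_0+I^n+Z$ be the corresponding solutions, where $I^n_t=\int_0^tb^n(s,X^n_s)\,ds$.

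The processes $I^n$ are $K$-Lipschitz, so $(X_0,I^n,Z)$ is tight. Pass to a subsequence and to a Skorokhod representation, with limit $(X_0,I,Z)$. Independence of the future increments of $Z$ from the past of the triple is preserved in the limit. So (1.3) applies to $X=X_0+I+Z$, as well as to each $X^n$.

For fixed $m$, we have $\int_0^tb^m(s,X^n_s)\,ds\to\int_0^tb^m(s,X_s)\,ds$. By (1.3),
$$\mathbb E\int_0^t|b^n-b^m|(s,X_s^n)\,ds\le Ce^t\|b^n-b^m\|_{L^p([0,t]\times B_R)}+2Kt\,\mathbb P\Big(\sup_{s\le t}|X_s^n|\ge R\Big).$$
The same bound holds for $b-b^m$ along $X$. Let $n$, then $m$, then $R$ tend to infinity. This gives $I_t=\int_0^tb(s,X_s)\,ds$, and Theorem 2 is proved. ∎

## 6. Proof of Proposition 4

Existence follows from Theorem 2. Weak solutions correspond to càdlàg solutions of the martingale problem. By localization [6, Theorems 4.6.1–4.6.2], we may assume that $b$ is periodic. By [6, Theorem 4.4.2 and Corollary 4.4.3], it suffices to show that the initial law determines the law of each $X_t$.

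Every multiple of a period is a period. So it is enough to determine the law of $X_t$ modulo an arbitrary period, which we rescale to $1$.

Put $\theta=\arctan b$, $\Phi=e^{-H\theta+\mathrm i\theta}$ and $w=\operatorname{Re}\Phi$, as in Section 3. In the disc, $|\arg\Phi|\le\|\theta\|_\infty<\pi/2$. Hence $\Phi$ and $1/\Phi$ belong to the Hardy space $\mathcal H^1$, the functions $w^{\pm1}$ are integrable, and (3.2) holds with $\beta=b$.

The Helson–Szegő theorem [8, Ch. IV; 14] states that $H$ is bounded on $L^2(e^{u+Hv})$ whenever $u$ is bounded and $\|v\|_\infty<\pi/2$. Thus $H$ is bounded on $L^2(w)$ and on $L^2(1/w)$. In particular, Fourier partial sums converge in $L^2(w)$.

Fix $\lambda>0$ and a solution $X$, and let $\mu_0$ be its initial law modulo $1$. By (1.3), the measure $\int_0^\infty e^{-\lambda t}\,\mathbb P(X_t \bmod 1\in\cdot)\,dt$ has a density $\rho$. Itô's formula gives
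$$(H\rho+b\rho)'=\mu_0-\lambda\rho. \tag{6.1}$$
So $g=H\rho+b\rho$ is bounded, and $\rho+\mathrm iH\rho\in\mathcal H^1$.

We show that $\rho\in L^2(w)$. The holomorphic function $f=(\rho+\mathrm iH\rho)\Phi$ satisfies $|\arg f|\le\pi/2+\|\theta\|_\infty<\pi$, and $\operatorname{Im}f=wg$ on the circle. The functions $f_\epsilon=f/(1+\epsilon f)$ are therefore bounded and holomorphic, with
$$|f_\epsilon|\le C|f|,\qquad\operatorname{Re}f_\epsilon\ge-C|\operatorname{Im}f|.$$
The mean value property and Fatou's lemma give $f\in L^1(\mathbb T)$. Dominated convergence then gives $f\in\mathcal H^1$. So $\operatorname{Re}f=\text{const}-H(wg)$, and $f\in L^2(1/w)$. Since $\rho\le|f|/w$, we obtain $\rho\in L^2(w)$.

Let $\rho_1,\rho_2$ come from two solutions with the same initial law. By (6.1), $\rho_1-\rho_2$ has a periodic primitive $Q$ with
$$\lambda Q+HQ'+bQ'=0.$$
Since $-H\partial_x$ is a Markov generator, every real trigonometric polynomial $\phi$ satisfies $2\phi H\phi'\ge H(\phi^2)'$. By (3.2),
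$$2\int\phi\,(H\phi'+b\phi')\,w\ge\int(\phi^2)'\,(bw-Hw)=0.$$
Let $\phi$ run through the Fourier partial sums of $Q$. Then $\phi'\to Q'$ in $L^2(w)\subset L^1$, so $\phi\to Q$ uniformly. In the limit, $-\lambda\int Q^2w\ge0$. Hence $Q=0$ and $\rho_1=\rho_2$. Uniqueness of Laplace transforms and right-continuity of paths finish the proof. ∎
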